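\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Rex}{\mathcal R_{\mathrm{ex}}}
\newcommand{\Rad}{\mathcal R_{\mathrm{ad}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ave}{Ave}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}
\title{Minimax estimation of the spectrum of a large integrated covariance matrix under microstructure noise}
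\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the eigenvalues of the integrated covariance matrix of a $p$-dimensional continuous martingale from $n$ noisy observations. Existing methods for large $p$ need structure, such as a spot covariance that varies in time only through a scalar factor. We assume only that the spot covariance is bounded.

When the volatility is independent of the driving Brownian motion, we show that the minimax risk for the mean absolute error is of order
$$\min\big\{1,\ \log(1+\sqrt{p/m})/\log(1+p)\big\},\qquad m=\min\{n,\sqrt n/\tau\},$$
uniformly in $n$, $p$ and the noise level $\tau$. The estimator is built from randomly ordered products of pre-averaged data. A special case is the minimax rate for the spectrum of a covariance matrix from an i.i.d.\ sample. When the volatility may react to past prices, consistent estimation is possible under noise of fixed level if and only if $p\le n^{1/2+o(1)}$, and without noise if and only if $p=o(n)$.
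\end{abstract}

\section{Introduction}

Suppose that $p$ log-prices are recorded on a regular grid of $[0,1]$, giving the vectors
\begin{equation}\label{data}
Z_j=X_{j/n}+\epsilon_j\in\R^p,\qquad j=0,\ldots,n.
\end{equation}
The $\epsilon_j$ model microstructure noise, and the latent price is the continuous martingale
\begin{equation}\label{price}
X_t=\int_0^t\sigma_s\,dW_s,
\end{equation}
where $W$ is a $p$-dimensional Brownian motion and $\sigma_s$ is a $p\times p$ matrix. The risk accumulated by the market over the period is described by the integrated covariance matrix
$$\Sigma=\int_0^1c_t\,dt,\qquad c_t=\sigma_t\sigma_t^\top .$$
We want to recover its eigenvalues $\lambda_1(\Sigma)\le\cdots\le\lambda_p(\Sigma)$.

Under noise, an entry of $\Sigma$ is estimated only as well as from about $\sqrt n$ clean returns. For a trading day sampled every second, $\sqrt n$ is close to $150$, which is smaller than many portfolios. The eigenvalues of the usual matrix estimators are then distorted, as in the Mar\v cenko--Pastur law. The distortion depends on the whole unknown path $t\mapsto c_t$, and not only on $\Sigma$. We ask whether it can nevertheless be removed, up to which dimension, and how accurately.

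\subsection{Estimating a spectrum in high dimension: some history}

\subsubsection*{Independent and identically distributed data}
For a sample of size $n$ with $p/n$ converging to a constant, El Karoui \cite{EK} and later Ledoit and Wolf \cite{LW} obtained consistent estimators by inverting the Mar\v cenko--Pastur equation. Kong and Valiant \cite{KV} estimated the first $k$ spectral moments without bias, using sums over cycles of distinct observations. They deduced that any fixed accuracy is attainable with a sample size sublinear in $p$. The constants in their bound grow like $k^{O(k)}$, which leads to an error of order $\log\log p/\log p$ when $p\asymp n$. Smooth spectral functionals are studied by Koltchinskii \cite{Ko}. We are not aware of matching upper and lower bounds for the spectrum itself, even for Gaussian samples.

\subsubsection*{High-frequency data}
In fixed dimension, the optimal rate $n^{-1/4}$ under noise goes back to Gloter and Jacod \cite{GJ}; see also Rei\ss\ \cite{Re}. It is attained by the pre-averaging method of Podolskij and Vetter \cite{PV} and Jacod {\it et al.} \cite{JLMPV}, which was extended to matrices in \cite{CKP}. Optimal rates for large sparse matrices are due to Tao, Wang and Zhou \cite{TWZ}.

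The spectral problem was raised by Zheng and Li \cite{ZL}. They showed that the limiting spectrum of the realised covariance depends on the time variation of $c$. They also found a consistent procedure for their ``class $\mathcal C$'', in which $\sigma_t$ is a scalar process times a fixed matrix. Xia and Zheng \cite{XZ} treated noisy data with $p\asymp\sqrt n$, again using this structure to reach the spectrum of $\Sigma$. In class $\mathcal C$ all correlations are constant in time and all volatilities move in proportion. For more general deterministic volatility and no noise, Heinrich and Podolskij \cite{HP} computed the limiting moments of the realised covariance, which involve mixed moments of the matrices $c_t$ at different times. To our knowledge, the recovery of the spectrum of $\Sigma$ for a general volatility path has remained open, and the optimal rate is unknown even within class $\mathcal C$.

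\subsection{Our results}

We start from the idea by which Hoffmann, Munk and Schmidt-Hieber \cite{HMS} estimate a scalar volatility path. They cut the time interval into $m\asymp\sqrt n$ blocks and form bias-corrected squares of differences of local averages. These behave like $m$ direct measurements of the local variance, and a sum of them can be split into sums over disjoint windows. The target is then expanded in a basis, and each coefficient is estimated from these measurements.

The coefficients in \cite{HMS} are linear in the volatility. Ours are the Fourier coefficients $p^{-1}\tr e^{\ii u\Sigma}$ of the spectral distribution, so we must multiply the local measurements, which do not commute. The construction has two steps.
\begin{enumerate}
\item By pre-averaging, we build conditionally independent matrices $A_1,\ldots,A_N$ whose means are small and add up to approximately $\Sigma$.
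\item We average the product $\prod_i(\Id+\ii uA_i)$ over all orderings of its factors, truncating its degree when $p$ is large. Each factor occurs once, so the sampling error produces no bias. Averaging over orderings turns a time-ordered exponential into $e^{\ii u\Sigma}$, and also reduces the variance to the level needed for the optimal rate.
\end{enumerate}

Theorems \ref{upper} and \ref{lower} give the minimax rate, up to universal constants, when the volatility is independent of $W$. For $p\asymp\sqrt n$ and a fixed noise level it is $1/\log n$. Arbitrary time variation and an unknown noise distribution do not change the rate. Corollary \ref{iid} settles the i.i.d.\ problem.

We then allow the volatility to depend on past prices in any way. Under noise, the range of dimensions in which the spectrum can be recovered is unchanged (Theorem \ref{adupper}). Without noise, recovery is impossible when $p\asymp n$ (Theorem \ref{adlower}). Some restriction on the model is therefore unavoidable in the regime of \cite{ZL}.

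Section \ref{sec:main} states the results, Section \ref{sec:est} constructs and analyses the estimator, and Section \ref{sec:proofs} contains the remaining proofs.

\section{Main results}\label{sec:main}

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. Unless stated otherwise, the symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants.

\subsection{The observation model}

Fix $n,p\ge1$ and $0\le\tau\le\sqrt n$, and let $(\F_t)_{0\le t\le1}$ be a filtration for which $W$ is a Brownian motion.

\begin{assumption}\label{basic}
The process $\sigma$ in \eqref{price} is progressively measurable and $\|\sigma_t\|\le1$. The vectors $\epsilon_0,\ldots,\epsilon_n$ are centred, mutually independent and independent of $\F_1$, and $\|\Cov(\epsilon_j)\|\le\tau^2$.
\end{assumption}

\begin{assumption}[Exogenous volatility]\label{exo}
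The path of $\sigma$ is $\F_0$-measurable.
\end{assumption}

\subsubsection*{Discussion of Assumptions \ref{basic} and \ref{exo}}
No smoothness, sparsity or nondegeneracy of $\sigma$ is required. The bound $1$ can be replaced by any known bound after rescaling. The noise needs only two moments. Its law may change with $j$, and its coordinates may be dependent. Assumption \ref{exo} covers deterministic volatility and stochastic volatility independent of $W$. We do not treat drift, jumps, asynchronous trading or serially dependent noise.

\subsection{Loss function and minimax risk}

For nondecreasing vectors $\lambda,\lambda'\in\R^p$, let
$$d(\lambda,\lambda')=\frac1p\sum_{k=1}^p|\lambda_k-\lambda'_k|.$$
This is the loss used in \cite{KV}. It equals the $L^1$ distance between the two empirical distribution functions. For symmetric matrices, the Hoffman--Wielandt inequality gives
\begin{equation}\label{HW}
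d\big(\lambda(S),\lambda(S')\big)\le p^{-1/2}\|S-S'\|_F .
\end{equation}
As in \cite{HMS}, the target may be random, and the loss is averaged over its law.

\begin{definition}
The minimax risk for adapted volatility is
$$\Rad(n,p,\tau)=\inf_{\widehat\lambda}\ \sup\ \E\,d\big(\widehat\lambda,\lambda(\Sigma)\big).$$
The infimum is over all nondecreasing vectors computed from \eqref{data}, and the supremum is over all models satisfying Assumption \ref{basic}. The risk $\Rex(n,p,\tau)$ is defined in the same way under Assumptions \ref{basic} and \ref{exo}.
\end{definition}

Clearly $\Rex\le\Rad\le1$. Since $d$ is convex, any auxiliary randomisation in an estimator can be averaged out without increasing its risk.

\subsection{Optimal error bounds}

Define the effective sample size and the rate by
\begin{equation}\label{rate}
m=\min\Big\{n,\frac{\sqrt n}{\tau}\Big\}\ge1,\qquad
r(p,m)=\min\Big\{1,\ \frac{\log(1+\sqrt{p/m})}{\log(1+p)}\Big\},
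\end{equation}
with $m=n$ if $\tau=0$.

\begin{theorem}\label{upper}
For all $n,p\ge1$ and $0\le\tau\le\sqrt n$, we have $\Rex(n,p,\tau)\lesssim r(p,m)$.
\end{theorem}

\begin{theorem}\label{lower}
In the same range, $\Rex(n,p,\tau)\gtrsim r(p,m)$. The bound holds even if $\sigma$ is deterministic and constant and the $\epsilon_j$ have law $\mathcal N(0,\tau^2\Id)$.
\end{theorem}

\begin{remark}
For $p\le m$ the rate is $\sqrt{p/m}/\log(1+p)$. This improves by a logarithmic factor on the bound $\sqrt{p/m}$ obtained by first estimating the matrix. For $p\ge2m$ the rate is $\log(p/m)/\log p$.
\end{remark}

\begin{corollary}\label{iid}
Fix $\beta\ge2$. Let $Y_1,\ldots,Y_n$ be i.i.d.\ and centred in $\R^p$, with covariance matrix $\Sigma$. Assume that $\|\Sigma\|\le1$ and $\Var(Y_1^\top BY_1)\le\beta\|B\|_F^2$ for all symmetric $B$. The minimax risk for $\lambda(\Sigma)$ over this class, and over its Gaussian members, is of order $r(p,n)$, with constants depending only on $\beta$.
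\end{corollary}

We now drop Assumption \ref{exo}.

\begin{theorem}\label{adupper}
We always have $\Rad(n,p,\tau)\lesssim\sqrt{p/m}$. If $m\le n^{2/3}$, then also
\begin{equation}\label{adrate}
\Rad(n,p,\tau)\lesssim\frac{\log\big((2+p/m)\log(2+p)\big)}{\log(1+p)}.
\end{equation}
\end{theorem}

\begin{theorem}\label{adlower}
For all $n,p\ge1$, we have $\Rad(n,p,0)\asymp\min\{1,\sqrt{p/n}\}$.
\end{theorem}

\begin{corollary}\label{thresholds}
Let $\tau$ be fixed, $p=p_n$ and $n\to\infty$. The minimax risk tends to zero if and only if the corresponding condition below holds.
\begin{center}
\upshape
\begin{tabular}{l|cc}
 & exogenous volatility & adapted volatility\\ \hline
$\tau>0$ & $\limsup\log p/\log n\le1/2$ & $\limsup\log p/\log n\le1/2$\\
$\tau=0$ & $\limsup\log p/\log n\le1$ & $p/n\to0$
\end{tabular}
\end{center}
\end{corollary}

\begin{proof}
The last entry is Theorem \ref{adlower}. The other three conditions read $\limsup\log p/\log m\le1$. If this fails, $r(p,m)$ is bounded below along a subsequence. If it holds, use the bound $\sqrt{p/m}$ when $p\le\sqrt m$. When $p>\sqrt m$, the numerators in \eqref{rate} and \eqref{adrate} are $o(\log m)$, while the denominators exceed $\frac12\log m$.
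\end{proof}

\begin{remark}
The bound \eqref{adrate} matches Theorem \ref{lower} when $p\ge m\log(2+p)$. For smaller $p$ we do not determine the exact order of $\Rad$ under noise. The gap is a factor $\log\log p$ when $p\asymp m$, and at most a factor $\log(1+p)$ when $p\le m$.
\end{remark}

\section{Pre-averaging and randomly ordered products}\label{sec:est}

\subsection{Estimating local covariance matrices}\label{sec:pre}

Let $h$ be an even integer with $M=\lfloor n/h\rfloor\ge8$. In each block we average the even and the odd observations separately:
$$\Ave^a(Z)_b=\frac2h\sum_{\substack{bh\le j<(b+1)h\\ j\equiv a\bmod2}}Z_j,\qquad a\in\{0,1\},\quad b=0,\ldots,M-1 .$$
For $i=1,\ldots,M-3$, set
\begin{gather*}
y_i=\Ave^0(Z)_{i+1}-\Ave^0(Z)_i,\qquad y_i'=\Ave^1(Z)_{i+2}-\Ave^1(Z)_{i-1},\\
Q_i=\tfrac12\big(y_iy_i'^\top+y_i'y_i^\top\big).
\end{gather*}
The matrix $Q_i$ is our version of the bias-corrected square in \cite{HMS}. The noises in $y_i$ and $y_i'$ are independent, so no estimate of the noise covariance has to be subtracted. The second window is wider than the first. This makes the weights given to $c_t$ add up to exactly one away from the endpoints, which is why no regularity in time is needed.

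Matrices whose indices differ by at least four use disjoint blocks. Keeping every fourth one would be biased for a rapidly oscillating volatility, so we select at random. Let $(\xi_i)_{i\in\mathbb Z}$ be fair coins with values in $\{0,1\}$, independent of each other and of the model, and put
$$\chi_i=\xi_i(1-\xi_{i-1})(1-\xi_{i-2})(1-\xi_{i-3}).$$
Then $\E\chi_i=1/16$, and indices with $\chi_i=1$ are at least four apart. Moreover $\chi_i$ and $\chi_{i'}$ are independent if $|i-i'|\ge4$. The matrices $16\chi_iQ_i$, or sums of them, are the input of the next step.

\subsection{The spectrum estimator}

It is convenient to isolate the properties that are needed.

\begin{assumption}\label{abstract}
The real symmetric $p\times p$ random matrices $A_1,\ldots,A_N$ are independent and square integrable. For a known $\gamma>0$, all $i$ and all symmetric $B$, they and their means $S_i=\E A_i$ satisfy
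$$\|S_i\|\le\frac1N,\qquad\Var\big(\tr(BA_i)\big)\le\frac{\gamma}{pN}\|B\|_F^2 .$$
\end{assumption}

The target is the spectrum of $S=\sum_iS_i$, which lies in $[-1,1]$. The number $\gamma$ plays the role of the ratio of dimension to sample size. For $\lambda\in\R^p$, let $\varphi_\lambda(u)=p^{-1}\sum_ke^{\ii u\lambda_k}$. We estimate $\varphi(u):=\varphi_{\lambda(S)}(u)=p^{-1}\tr e^{\ii uS}$ by
\begin{equation}\label{Phi}
\Phi_{u,K}=\frac1p\sum_{k=0}^K\frac{(\ii u)^k}{k!}\sum_{i_1,\ldots,i_k\ \mathrm{distinct}}\tr(A_{i_1}\cdots A_{i_k}).
\end{equation}
The inner sums are cycle statistics as in \cite{KV}, taken here in all orders. Let $\omega$ be a uniformly random ordering of $\{1,\ldots,N\}$, and let $\prod^\omega$ denote a product taken in that order. Then
\begin{equation}\label{product}
\Phi_{u,K}=\frac1p\sum_{|J|\le K}(\ii u)^{|J|}\,\E_\omega\tr\prod_{j\in J}^\omega A_j,
\qquad
\Phi_{u,N}=\frac1p\,\E_\omega\tr\prod_{j\le N}^\omega(\Id+\ii uA_j).
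\end{equation}
For an integer $T\ge1$, we define $\widehat\lambda_{T,K}$ as a measurable minimiser of
$$\sum_{u=1}^Tu^{-2}\big|\Phi_{u,K}-\varphi_\lambda(u)\big|^2$$
over nondecreasing $\lambda\in[-1,1]^p$. We set $\widehat\lambda_{0,K}=0$. Our concern is statistical accuracy, and we do not claim that \eqref{Phi} can be evaluated in polynomial time.

\subsection{Convergence rates}

Put $V(x)=x^2(e^{3x}+e^{6x^2/p})$. The next two results are proved in Section \ref{sec:proofs}.

\begin{theorem}[Moment bounds]\label{moments}
Suppose that Assumption \ref{abstract} holds and that $1\le u\le\sqrt N$. Then
$$|\E\Phi_{u,N}-\varphi(u)|\le\frac{2u^2}N,\qquad\Var(\Phi_{u,N})\le\frac{e}{p^2}V(u\sqrt\gamma).$$
If $\gamma\ge1$ and $K\ge6u$, then
$$|\E\Phi_{u,K}-\varphi(u)|\le\frac{2u^2}N+2^{-K},\qquad\Var(\Phi_{u,K})\le\frac{e^{2u}\gamma^K}{p^2}V(u).$$
\end{theorem}

\begin{lemma}[Inversion]\label{inversion}
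Let $\lambda,\lambda'\in[-1,1]^p$ be nondecreasing, and let $D^2=\sum_{u=1}^Tu^{-2}|\varphi_\lambda(u)-\varphi_{\lambda'}(u)|^2$. Then
$$d(\lambda,\lambda')\lesssim T^{-1}+\min\{D,\,pD^2\}.$$
\end{lemma}

The bound by $D$ is a smoothing inequality of a known type; see \cite{MMRS} for a Chebyshev version. The bound by $pD^2$ uses that all atoms have mass $1/p$. It is needed when $p$ is small compared with $N$.

\begin{theorem}\label{performance}
Suppose that Assumption \ref{abstract} holds.
\begin{enumerate}
\item[(i)] If $\gamma\ge1$ and $1\le T^3\le N$, then
$$\E\,d\big(\widehat\lambda_{T,6T},\lambda(S)\big)\lesssim T^{-1}+p^{-1}(8\gamma)^{3T}.$$
\item[(ii)] Let $\gamma\ge p/N$. If $\gamma\le1$, take $T=\lfloor\log(1+p)/(6\sqrt\gamma)\rfloor$ and $K=N$. If $\gamma>1$, take $T=\lfloor\log p/(6\log(8\gamma))\rfloor$ and $K=6T$. Then
$$\E\,d\big(\widehat\lambda_{T,K},\lambda(S)\big)\lesssim\min\Big\{1,\frac{\log(1+\sqrt\gamma)}{\log(1+p)}\Big\}.$$
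\end{enumerate}
\end{theorem}

\begin{proof}
The loss never exceeds $2$. By the definition of the estimator, the quantity $D$ for the pair $\widehat\lambda_{T,K}$, $\lambda(S)$ satisfies
$$D^2\le4\sum_{u=1}^Tu^{-2}|\Phi_{u,K}-\varphi(u)|^2.$$

(i) We may assume $T\le p$, since otherwise the bound exceeds $1$. Then $V(u)\le2u^2e^{6T}$ for $u\le T$, and Theorem \ref{moments} gives
$$\E D^2\lesssim\frac{T^3}{N^2}+2^{-12T}+\frac{Te^{8T}\gamma^{6T}}{p^2}\lesssim\frac1{T^2}+\frac{(8\gamma)^{6T}}{p^2}.$$
We conclude with the bound by $D$ in Lemma \ref{inversion}.

(ii) If $T=0$, the asserted rate is bounded below by a universal constant and there is nothing to prove. Let $T\ge1$ and write $L=\log(1+p)$, so that $L^2\le p$.

If $\gamma>1$, then $\gamma\le p^{1/6}$, and so $N\ge p/\gamma\ge p^{5/6}\ge T^3$. Also $(8\gamma)^{3T}\le\sqrt p$. By (i), the risk is $\lesssim1/T\asymp\log(1+\sqrt\gamma)/L$.

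If $\gamma\le1$, then $T^2\le p/\gamma\le N$. For $u\le T$ we have $u\sqrt\gamma\le L/6$, whence $V(u\sqrt\gamma)\lesssim u^2\gamma\sqrt p$. We use the bound by $pD^2$ in Lemma \ref{inversion}, followed by $T\asymp L/\sqrt\gamma$ and $1/N\le\gamma/p$. The risk is at most a constant times
$$\frac1T+\frac{pT^3}{N^2}+\frac{T\gamma}{\sqrt p}\lesssim\sqrt\gamma\Big(\frac1L+\frac{L^3}p+\frac L{\sqrt p}\Big)\lesssim\frac{\sqrt\gamma}L .$$
This is the asserted rate.
\end{proof}

\section{Proofs}\label{sec:proofs}

We write $(x)_k=x(x+1)\cdots(x+k-1)$.

\subsection{Proof of Theorem \ref{moments}}

\subsubsection*{The bias}
Random orderings are a familiar way to improve product formulas in Hamiltonian simulation \cite{Ca,COS}. The estimate that we need follows from a comparison with Poisson multiplicities.

For nonnegative integers $\nu_1,\ldots,\nu_N$, take $\nu_j$ labelled copies of $\Id+\ii uS_j$ for each $j$. Let $P(\nu)$ be the average of their product over all orderings. By independence and \eqref{product},
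$$\E\Phi_{u,N}=p^{-1}\tr P(1,\ldots,1).$$
Suppose instead that the $\nu_j$ are independent Poisson variables of mean one. Their sum $\bar\nu$ is Poisson of mean $N$. Given $\bar\nu$, the indices of the randomly ordered factors are i.i.d.\ and uniform on $\{1,\ldots,N\}$. Hence
$$\E P(\nu)=\E\big[(\Id+\ii uS/N)^{\bar\nu}\big]=e^{\ii uS}.$$

We pass from one case to the other by changing one coordinate $\nu_j$ at a time. Expanding the copies of $\Id+\ii uS_j$ gives
$$P(\nu)=\sum_{k\ge0}\binom{\nu_j}k(\ii u)^kR_k .$$
Here $R_k$ is the average over orderings of the product of $k$ copies of $S_j$ and the factors with index different from $j$. It does not depend on $\nu_j$. Since $S_l$ is real symmetric,
\begin{equation}\label{unitary}
\|\Id+\ii uS_l\|\le b:=1+u^2/(2N^2),
\end{equation}
and therefore $\|R_k\|\le N^{-k}\prod_{l\ne j}b^{\nu_l}$. We have $\E b^{\nu_l}\le e^{b-1}$, whether $\nu_l$ is Poisson or equal to one. For Poisson $\nu_j$ we have $\E\binom{\nu_j}k=1/k!$, which agrees with $\binom1k$ for $k=0,1$. One replacement thus changes $\E P(\nu)$ in operator norm by at most
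$$e^{u^2/(2N)}\sum_{k\ge2}\frac{(u/N)^k}{k!}\le\frac{2u^2}{N^2}.$$
Summing over $j$ proves the first bias bound. The second follows because, for $K\ge6u$,
$$|\E\Phi_{u,K}-\E\Phi_{u,N}|\le\sum_{k>K}\frac{u^k}{k!}\le\sum_{k>K}\Big(\frac{eu}k\Big)^k\le2^{-K}.$$

\subsubsection*{Preliminaries for the variance: averaging over cyclic orders}
Let $I$ be a set of size $k\ge1$, let $s$ be a cyclic permutation of $I$, and let $U=(U_i)_{i\in I}$ be complex $p\times p$ matrices. List $I$ as $i_1,\ldots,i_k$ with $i_{l+1}=s(i_l)$. The multilinear form
\begin{equation}\label{form}
(H_i)_{i\in I}\longmapsto\tr\big(H_{i_1}U_{i_1}\cdots H_{i_k}U_{i_k}\big)
\end{equation}
has a coefficient vector $\Xi(s,U)\in\mathbb C^{p^{2k}}$. The coefficient of $\prod_iH_i(a_i,b_i)$ is $\prod_iU_i(b_i,a_{s(i)})$.

\begin{lemma}\label{cyclic}
Let $(s,U)$ be random. Assume that $s$ is uniform among the cyclic permutations of $I$, and that $\prod_i\|U_i\|\le\kappa$ almost surely. Then
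$$\big|\E\,\Xi(s,U)\big|^2\le\kappa^2\frac{(p)_k}{(k-1)!}.$$
\end{lemma}

\begin{proof}
Let $(s',U')$ be an independent copy. The left side is the expected inner product of $\Xi(s',U')$ and $\Xi(s,U)$. After summation over the $b_i$, this inner product equals
$$\sum_{(a_i)}\ \prod_{i\in I}\big((U_i')^*U_i\big)(a_{s'(i)},a_{s(i)}).$$
The sum factorises into one trace for each cycle of $s\circ(s')^{-1}$, and each matrix $(U_i')^*U_i$ appears in exactly one trace. Its modulus is therefore at most $\kappa^2p^{\cyc(s\circ(s')^{-1})}$, where $\cyc$ counts cycles. Given $s'$, the permutation $s\circ(s')^{-1}$ takes each value with probability at most $1/(k-1)!$. Finally, the sum of $p^{\cyc(\cdot)}$ over all permutations of $I$ is $(p)_k$.
\end{proof}

\subsubsection*{Completion of the proof}
The statistic $\Phi_{u,K}$ is affine in each $A_i$. Substituting $A_i=S_i+H_i$ gives its Hoeffding decomposition
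$$\Phi_{u,K}-\E\Phi_{u,K}=\frac1p\sum_{I\ne\emptyset}(\ii u)^{|I|}\ \Theta_I\cdot\bigotimes_{i\in I}H_i,$$
where the $\Theta_I$ are deterministic coefficient vectors. The terms are orthogonal, because the $H_i$ are independent and centred. Viewed as a vector of $\R^{p^2}$, $H_i$ has a covariance matrix of norm at most $\gamma/(pN)$. The covariance matrix of $\bigotimes_{i\in I}H_i$ is the tensor product of these matrices. Hence
\begin{equation}\label{hoeffding}
\Var(\Phi_{u,K})\le\frac1{p^2}\sum_{I\ne\emptyset}\Big(\frac{\gamma u^2}{pN}\Big)^{|I|}|\Theta_I|^2 .
\end{equation}
We shall also use that, for $x\ge0$,
\begin{equation}\label{series}
\sum_{k\ge1}\frac{x^{2k}(p)_k}{p^k\,k!\,(k-1)!}\le x^2\sum_{l\ge0}\Big(\frac{(2x^2)^l}{(l!)^2}+\frac{(2ex^2/p)^l}{l!}\Big)\le V(x).
\end{equation}
Indeed, with $l=k-1$, we have $(p)_k/p^k\le(1+l/p)^l\le2^l+(2e/p)^ll!$.

\smallskip
\noindent$\bullet$ {\bf The case $K=N$.} By the second formula in \eqref{product}, $\Theta_I=\E_\omega\Xi(s,U)$. Here $s$ is the cyclic order induced by $\omega$ on $I$, which is uniform. The matrix $U_i$ is the product of the factors $\Id+\ii uS_j$ lying cyclically between $i$ and $s(i)$. By \eqref{unitary}, $\prod_i\|U_i\|\le b^N\le e^{1/2}$. There are at most $N^k/k!$ sets $I$ of size $k$. Lemma \ref{cyclic}, \eqref{hoeffding} and \eqref{series} with $x=u\sqrt\gamma$ now give the first variance bound.

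\smallskip
\noindent$\bullet$ {\bf The truncated case.} We have $\Theta_I=0$ if $|I|>K$. Otherwise, by the first formula in \eqref{product}, $\Theta_I$ is a sum of vectors $\E_\omega\Xi(s,U^J)$ over the sets $J$ disjoint from $I$ with $|J|\le K-|I|$. The matrices $U_i^J$ are products of the $S_j$, $j\in J$, each used once overall, so $\prod_i\|U^J_i\|\le u^{|J|}N^{-|J|}$ once the scalar $(\ii u)^{|J|}$ is absorbed into one of them. Since $\sum_J(u/N)^{|J|}\le e^u$, Lemma \ref{cyclic} and the triangle inequality yield
$$|\Theta_I|^2\le e^{2u}(p)_k/(k-1)!,\qquad k=|I|.$$
We insert this in \eqref{hoeffding}, bound $\gamma^k$ by $\gamma^K$, and apply \eqref{series} with $x=u$. \qed

\subsection{Proof of Lemma \ref{inversion}}

Let $G$ be the difference of the empirical distribution functions of $\lambda$ and $\lambda'$. It vanishes outside $[-1,1]$, and we extend it from $[-\pi,\pi]$ periodically. Put $g(x)=G(x)-G(x+\pi)$. The two terms have disjoint supports, so $\|g\|_{L^1}=2d(\lambda,\lambda')$, where norms are taken over one period. The function $g$ has mean zero, total variation at most $4$, and values in $p^{-1}\mathbb Z$. Integration by parts gives, for integers $u\ne0$,
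$$\Big|\int_{-\pi}^\pi g(x)e^{\ii ux}dx\Big|\le\frac2{|u|}\,|\varphi_\lambda(u)-\varphi_{\lambda'}(u)|.$$

Let $\mathcal J$ be a Jackson kernel: a nonnegative trigonometric polynomial of degree at most $T$, with integral one and $\int_{-\pi}^\pi|x|\mathcal J(x)dx\lesssim1/T$. Set $f=g*\mathcal J$. The bound on the variation gives $\|g-f\|_{L^1}\lesssim1/T$, and Parseval's identity gives $\|f\|_{L^2}\lesssim D$. It remains to integrate the two pointwise inequalities
$$|g|\le|g-f|+|f|,\qquad|g|\le2|g-f|+4pf^2 .$$
The second is clear where $|f|\le|g|/2$. Elsewhere $4pf^2\ge pg^2\ge|g|$, because $pg$ is an integer. \qed

\subsection{Proof of Theorem \ref{upper} and Corollary \ref{iid}}

\subsubsection*{Preliminaries: estimates for the pre-averaged matrices}
In the notation of Section \ref{sec:pre}, write $y_i=x_i+e_i$ and $y_i'=x_i'+e_i'$ for the contributions of $X$ and of the noise. The vectors $e_i$ and $e_i'$ are centred and independent, and their covariance matrices have norm at most
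$$\eta:=4\tau^2/h .$$

Put $t_b=bh/n$. The contribution of $X$ to $\Ave^a(Z)_b$ is $\int_0^1G_b^a\,dX$, where $G^a_b(t)$ is the fraction of the averaged indices $j$ with $j/n\ge t$. This function takes values in $[0,1]$, equals one on $[0,t_b]$ and vanishes on $[t_{b+1},1]$. Consequently
$$x_i=\int_0^1g_i\,dX,\quad g_i=G^0_{i+1}-G^0_i,\qquad x_i'=\int_0^1g_i'\,dX,\quad g'_i=G^1_{i+2}-G^1_{i-1}.$$
Both weights take values in $[0,1]$ and vanish outside the window $[t_{i-1},t_{i+3}]$, whose length is at most $4/M$. In addition, $g_i$ vanishes outside $[t_i,t_{i+2}]$, on which $g_i'=1$. Thus $g_ig_i'=g_i$. Define
$$C_i=\int_0^1g_i(t)c_t\,dt,\qquad Q_i^X=\tfrac12\big(x_ix_i'^\top+x_i'x_i^\top\big).$$

\begin{lemma}\label{preav}
Under Assumption \ref{basic}, the following hold for every symmetric matrix $B$.
\begin{enumerate}
\item[(i)] $\|C_i\|\le2/M$, $\ \|\sum_iC_i-\Sigma\|\le5/M$, and $\E\|\sum_i16\chi_iC_i-\Sigma\|_F^2\lesssim p/M$.
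\item[(ii)] $\E\|\sum_ia_i(Q_i^X-C_i)\|_F^2\lesssim p^2/M$ for all deterministic $a_i\in[0,16]$.
\item[(iii)] Given $\F_1$, matrices $Q_i$ with indices at least four apart are independent, with means $Q_i^X$, and
$$\Var\big(\tr(BQ_i)\mid\F_1\big)\le\eta\big(|Bx_i|^2+|Bx_i'|^2\big)+\eta^2\|B\|_F^2 .$$
\item[(iv)] Under Assumption \ref{exo}, such matrices are also independent given $\F_0$, with means $C_i$, and
$$\Var\big(\tr(BQ_i)\mid\F_0\big)\lesssim(M^{-1}+\eta)^2\|B\|_F^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound follows from the support of $g_i$. The sum $\sum_ig_i=G^0_{M-2}-G^0_1$ lies in $[0,1]$. It equals one on $[t_2,t_{M-2}]$, whose complement in $[0,1]$ has length at most $5/M$. This gives the second bound. Given $\F_1$, the matrices $(16\chi_i-1)C_i$ are centred, are orthogonal at lags four and more, and have squared Frobenius norm $\lesssim p/M^2$. This gives the third.

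(ii) By It\^o's product formula and $g_ig_i'=g_i$, the matrix $Q_i^X-C_i$ is centred given $\F_{t_{i-1}}$. It is $\F_{t_{i+3}}$-measurable. The terms in each residue class modulo four are therefore orthogonal. The Burkholder--Davis--Gundy inequality, applied to each coordinate, gives $\E|x_i|^4+\E|x_i'|^4\lesssim p^2/M^2$. Each term thus has second moment $\lesssim p^2/M^2$.

(iii) These matrices involve disjoint sets of noise vectors. Moreover
$$\tr\big(B(Q_i-Q_i^X)\big)=x_i^\top Be_i'+e_i^\top Bx_i'+e_i^\top Be_i'.$$
Given $\F_1$, the three terms are centred and uncorrelated. Their variances are at most $\eta|Bx_i|^2$, $\eta|Bx_i'|^2$ and $\eta^2\|B\|_F^2$.

(iv) Given $\F_0$, the process $X$ is centred Gaussian with independent increments, and the windows do not overlap. This gives the independence and the means. The covariance matrices of $x_i$ and $x_i'$ have norm at most $4/M$. Hence $\E[|Bx_i|^2+|Bx'_i|^2\mid\F_0]\le8\|B\|_F^2/M$, and Wick's formula gives $\Var(x_i^\top Bx_i'\mid\F_0)\le2(4/M)^2\|B\|_F^2$. Combine these with (iii).
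\end{proof}

\subsubsection*{Completion of the proof}
We first note that
\begin{equation}\label{floor}
r(p,m)\gtrsim m^{-1/2}.
\end{equation}
For $p\le m$ this follows from $\log(1+p)\le\sqrt p$. For $p>m$, the inequality $\log(1+p)\le\log(1+m)+\log(p/m)$ gives $r(p,m)\gtrsim1/\log(1+m)$.

By \eqref{floor} we may assume $m\ge30$. Let $h$ be the smallest even integer with $h\ge n/m$. Then $h\le3n/m$, and since $\tau^2/n\le m^{-2}$,
\begin{equation}\label{balance}
8\le M\asymp m,\qquad\eta\le4/m .
\end{equation}
Condition on $\F_0$ and on the coins. By Lemma \ref{preav}(i) and (iv), the matrices $A_i=\chi_iQ_i/2$ satisfy Assumption \ref{abstract} with $N=M-3$ and $\gamma=\kappa_0p/N\asymp p/m$, for a universal $\kappa_0\ge1$. Their means add up to $S$, where $32S=\sum_i16\chi_iC_i$. Let $\widehat\lambda$ be the estimator of Theorem \ref{performance}(ii). That theorem, \eqref{HW} and Lemma \ref{preav}(i) give
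$$\E\,d\big(32\widehat\lambda,\lambda(\Sigma)\big)\le32\,\E\,d\big(\widehat\lambda,\lambda(S)\big)+p^{-1/2}\E\|32S-\Sigma\|_F\lesssim r(p,m)+m^{-1/2}.$$
In view of \eqref{floor}, this proves Theorem \ref{upper}.

For the upper bound in Corollary \ref{iid}, apply Theorem \ref{performance}(ii) with $A_i=Y_iY_i^\top/n$, $N=n$ and $\gamma=\beta p/n$. The lower bound is Theorem \ref{lower} with $\tau=0$, because for constant deterministic $\sigma$ the vectors $\sqrt n(Z_j-Z_{j-1})$ are i.i.d.\ $\mathcal N(0,\Sigma)$. \qed

\subsection{Proof of Theorem \ref{adupper}}

\subsubsection*{The bound $\sqrt{p/m}$}
We may assume $m\ge30$, and we choose $h$ as in \eqref{balance}. Then
$$\E\|Q_i-Q_i^X\|_F^2\lesssim p^2(\eta/M+\eta^2)\lesssim p^2/M^2 .$$
By Lemma \ref{preav}(iii), these differences are orthogonal within each residue class modulo four. With parts (i) and (ii) of the lemma, this gives $\E\|\sum_iQ_i-\Sigma\|_F^2\lesssim p^2/m$. By \eqref{HW}, the eigenvalues of $\sum_iQ_i$ have risk $\lesssim\sqrt{p/m}$.

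\subsubsection*{The logarithmic bound}
We now take many more than $p$ windows, so that the latent pre-averaged returns already determine $\Sigma$ accurately. We then condition on the whole price path, and use the product estimator only to remove the noise.

Put $\rho=(2+p/m)\log(2+p)>2$ and $T=\lfloor\zeta\log p/\log\rho\rfloor$, where $\zeta>0$ is a small universal constant. If $T=0$, then \eqref{adrate} is trivial. Otherwise $\rho\le p^\zeta$. This implies $p\ge2^{1/\zeta}$, $m\ge p^{1-\zeta}$ and $T\le\log p\le p^\zeta$. Set $N=T^3$. For small $\zeta$,
$$n\ge m^{3/2}\ge p^{3(1-\zeta)/2}\ge2p^{1+3\zeta}\ge2pN .$$
We can therefore take $h=2\lfloor n/(2pN)\rfloor$, and then
$$pN\le M\le2pN,\qquad\eta\le8pN/m^2 .$$
Split $\{1,\ldots,M-3\}$ into $N$ groups $\Gamma_1,\ldots,\Gamma_N$ of at most $2p$ indices each.

\smallskip
\noindent$\bullet$ {\bf The latent returns.} Fix the coins, a group $\Gamma$ and a unit vector $z$. The variable $z^\top x_i$ is the increment, over the $i$-th window, of a continuous martingale whose bracket grows there by at most $4/M$. It is thus conditionally sub-Gaussian with variance proxy $4/M$, and
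$$\E\big[\exp\big(M(z^\top x_i)^2/16\big)\mid\F_{t_{i-1}}\big]\le\sqrt2 .$$
The selected windows do not overlap. Successive conditioning and Markov's inequality give
$$\PP\Big[\sum_{i\in\Gamma}\chi_i(z^\top x_i)^2>\frac{64p}M\Big]\le2^pe^{-4p}.$$
The same holds for $x_i'$. The unit sphere has a $1/4$-net of at most $9^p$ points, and the norm of a symmetric matrix is at most twice the maximum modulus of its quadratic form on this net. Hence, on an event $\Omega_0$ of probability at least $1-2Ne^{-p}$, we have for every $l$
\begin{equation}\label{groups}
\Big\|\sum_{i\in\Gamma_l}\chi_ix_ix_i^\top\Big\|\le\frac{128}N,\qquad\Big\|\sum_{i\in\Gamma_l}\chi_ix_i'x_i'^\top\Big\|\le\frac{128}N .
\end{equation}

\smallskip
\noindent$\bullet$ {\bf The noise.} Let $A_l=\frac1{128}\sum_{i\in\Gamma_l}\chi_iQ_i$. Condition on $\F_1$ and on the coins, and work on $\Omega_0$. By Lemma \ref{preav}(iii) the $A_l$ are independent. Since $\pm Q_i^X\le\frac12(x_ix_i^\top+x_i'x_i'^\top)$, their means have norm at most $1/N$ by \eqref{groups}. The same lemma and \eqref{groups} give
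$$pN\,\Var\big(\tr(BA_l)\big)\lesssim\big(p\eta+N(p\eta)^2\big)\|B\|_F^2\lesssim N^3(2+p/m)^4\|B\|_F^2\le\rho^9\|B\|_F^2 .$$
So Assumption \ref{abstract} holds with $\gamma=\kappa_1\rho^9$, where $\kappa_1\ge1$ is universal and does not depend on $\zeta$. For small $\zeta$ we have $(8\gamma)^{3T}\le\sqrt p$. By Theorem \ref{performance}(i), $2^{11}\widehat\lambda_{T,6T}$ estimates the spectrum of
$$\widetilde\Sigma=2^{11}S=\sum_i16\chi_iQ_i^X$$
with conditional risk $\lesssim1/T$.

\smallskip
\noindent$\bullet$ {\bf Conclusion.} By Lemma \ref{preav}(i), (ii) and \eqref{HW},
$$\E\,d\big(\lambda(\widetilde\Sigma),\lambda(\Sigma)\big)\lesssim\sqrt{p/M}\le1/T .$$
The estimator and $\lambda(\Sigma)$ are bounded, so the complement of $\Omega_0$ contributes $\lesssim Ne^{-p}\lesssim1/T$. The total risk is $\lesssim1/T$, which is \eqref{adrate}. \qed

\subsection{Proof of Theorem \ref{lower}}

We use two priors with matching moments. This method goes back to Lepski, Nemirovski and Spokoiny \cite{LNS}; see \cite{HJW} for its use with sorted vectors. The obstacle here is the unknown eigenbasis. We perturb only half of the eigenvalues and change their laws one at a time. Even when all the other perturbed eigenvectors are revealed, the remaining one is hidden in a space of dimension at least $p/2$. This reduces the problem to a single spike below the detection threshold, the regime studied in \cite{OMH}.

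\subsubsection*{Preliminaries: reduction to independent vectors}
Take Gaussian noise and $c_t\equiv\Sigma=\frac12(\Id+H)$, with $H$ symmetric and $\|H\|\le1/2$. The observation $Z_0$ is pure noise and can be discarded. The matrix $(\min\{j,j'\})_{1\le j,j'\le n}$ has eigenvalues
$$\varkappa_j=\Big(4\sin^2\frac{(2j-1)\pi}{4n+2}\Big)^{-1}\le\frac{9n^2}{4j^2},\qquad j=1,\ldots,n .$$
Diagonalising it and rescaling, we turn the data invertibly into independent vectors with laws
$$\mathcal N(0,\Id+w_jH),\qquad w_j=\frac{\varkappa_j}{\varkappa_j+2n\tau^2}\le\min\Big\{1,\frac{9n}{8\tau^2j^2}\Big\}.$$
Comparison with an integral shows that $\sum_jw_j^2\le2m$.

The laws under $H=\delta\,\Id$ and $H=0$ have Kullback--Leibler divergence at most $pm\delta^2/2$, and the two spectra are at distance $\delta/2$. Le Cam's two-point bound with $\delta=(4pm)^{-1/2}$ gives a risk $\gtrsim(pm)^{-1/2}$. This proves the theorem for $p$ below any fixed constant. From now on, $p$ exceeds a sufficiently large universal constant.

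\subsubsection*{The priors}
Set
$$(\delta,K)=\begin{cases}\big(\tfrac14\sqrt{p/m},\ \lceil4\log p\rceil\big)&\text{if }p\le4m,\\[2pt]
\big(\tfrac12,\ \lceil16\log p/\log(p/m)\rceil\big)&\text{if }p>4m.\end{cases}$$
In both cases $\delta\le1/2$, $16\le K\le\sqrt p$ and $\delta/K\asymp r(p,m)$.

Let $\mu_0$ and $\mu_1$ be the laws of $\delta\cos(\pi j/K)$ when $j$ is uniform among the even, respectively the odd, elements of $\{0,\ldots,2K-1\}$. A similar Chebyshev construction appears in \cite{KV}. The average of a trigonometric polynomial of degree less than $K$ over $K$ equispaced angles equals its mean. Hence $\mu_0$ and $\mu_1$ have the same moments of all orders less than $K$.

Define the $1$-Lipschitz function
$$f(x)=\min\big\{\delta/K,\ \mathrm{dist}(x,\mathrm{supp}\,\mu_0)\big\}.$$
If $j\in[K/4,3K/4]$ is odd, the mean value theorem shows that $\cos(\pi j/K)$ is at distance at least $1/K$ from $\cos(\pi(j\pm1)/K)$. There are at least $K/8$ such $j$. Therefore
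\begin{equation}\label{separation}
\mu_0[f=0]=1,\qquad\mu_1[f=\delta/K]\ge1/8 .
\end{equation}

Let $p'=\lceil p/2\rceil$, and let $v_1,\ldots,v_{p'}$ be the first columns of a Haar orthogonal matrix. Under prior $a\in\{0,1\}$, we take
$$H=\sum_{l=1}^{p'}\theta_lv_lv_l^\top,$$
where the $\theta_l$ are i.i.d.\ with law $\mu_a$ and independent of the $v_l$. Let $P_a$ be the resulting law of the data.

\begin{lemma}\label{TV}
We have $\TV(P_0,P_1)\le2/p$.
\end{lemma}

\begin{proof}
We change the law of one $\theta_l$ at a time. In the $l$-th step, condition on all pairs $(\theta_k,v_k)$ with $k\ne l$. The vector $v_l$ is then uniform on the unit sphere of the orthogonal complement of these $v_k$, which has dimension $q=p-p'+1\ge p/2$. The projection of the data on the span of these $v_k$ is independent of the projection on the complement, and its law does not involve $\theta_l$ or $v_l$.

Let $\ell_\theta$ be the density, with respect to the standard Gaussian law on $(\R^q)^n$, of the mixture of $\bigotimes_j\mathcal N(0,\Id+w_j\theta vv^\top)$ over uniform $v$. The triangle and Cauchy--Schwarz inequalities give
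$$\TV(P_0,P_1)\le p'\Delta,\qquad\Delta=\frac12\Big\|\int\ell_\theta\,(\mu_0-\mu_1)(d\theta)\Big\|_{L^2}.$$

For symmetric $A,B$ of norm at most $1/2$, the densities of $\mathcal N(0,\Id+A)$ and $\mathcal N(0,\Id+B)$ with respect to $\mathcal N(0,\Id)$ have inner product $\det(\Id-AB)^{-1/2}$. So, with $v,v'$ independent and uniform,
$$\langle\ell_\theta,\ell_{\theta'}\rangle=\E\prod_{j=1}^n\big(1-w_j^2\theta\theta'(v^\top v')^2\big)^{-1/2}=\sum_{k\ge0}\alpha_k(\theta\theta')^k .$$
We have
$$\prod_j(1-w_j^2z)^{-1/2}=\exp\Big(\sum_{k\ge1}\frac{z^k}{2k}\sum_jw_j^{2k}\Big)$$
and $\sum_jw_j^{2k}\le2m$. The Taylor coefficients of this product are thus nonnegative and at most those of $(1-z)^{-m}$, which are $(m)_k/k!$. Also $\E(v^\top v')^{2k}=(1/2)_k/(q/2)_k\le k!/(p/4)_k$. It follows that $0\le\alpha_k\le(m)_k/(p/4)_k$. Since the moments match,
$$\Delta^2=\frac14\sum_{k\ge0}\alpha_k\Big(\int\theta^k(\mu_0-\mu_1)(d\theta)\Big)^2\le\sum_{k\ge K}\delta^{2k}\prod_{j=0}^{k-1}\frac{m+j}{p/4+j}.$$

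If $p\le4m$, each ratio is at most $4m/p$, and $\Delta^2\le\frac43\,4^{-K}\le\frac43p^{-4}$.

If $p>4m$, each ratio is at most one. The first $K$ ratios are also at most $4(m+K)/p\le8\sqrt{m/p}$. Bounding a minimum by a geometric mean, we get
$$\Delta^2\le\tfrac43\min\big\{\tfrac14,\,2\sqrt{m/p}\big\}^K\le\tfrac43(m/p)^{K/4}\le\tfrac43p^{-4}.$$
In both cases $p'\Delta\le2/p$.
\end{proof}

\subsubsection*{Completion of the proof}
Let $\Psi(\lambda)=p^{-1}\sum_kf(2\lambda_k-1)$, so that $|\Psi(\lambda)-\Psi(\lambda')|\le2d(\lambda,\lambda')$. Put $\psi_0=(1-p'/p)f(0)$ and $\varepsilon=\delta/(32K)$. By \eqref{separation}, $\Psi(\lambda(\Sigma))=\psi_0$ under prior $0$. By \eqref{separation} and Chebyshev's inequality, $\Psi(\lambda(\Sigma))\ge\psi_0+\varepsilon$ with probability at least $3/4$ under prior $1$.

Given an estimator $\widehat\lambda$, decide for prior $1$ when $\Psi(\widehat\lambda)\ge\psi_0+\varepsilon/2$. By Lemma \ref{TV}, the two error probabilities add up to at least $3/4$. Outside the exceptional event under prior $1$, an error forces $d(\widehat\lambda,\lambda(\Sigma))\ge\varepsilon/4$. One of the two Bayes risks is therefore at least $\varepsilon/16\asymp r(p,m)$. The maximal risk over constant deterministic volatilities is no smaller. \qed

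\subsection{Proof of Theorem \ref{adlower}}

The upper bound is contained in Theorem \ref{adupper}. For $n=1$ or for bounded $p$, the lower bound follows from Theorem \ref{lower}. Let $n\ge2$ and let $p$ be large. We construct two models with the same law of the observations and different spectra. We use the fact that a posterior draw and the true parameter have the same joint law with the data, known in statistical physics as the Nishimori identity \cite{ZK}.

\subsubsection*{Preliminaries}
We need the following consequence of the entropy estimates for Grassmann manifolds \cite{Sz,Pa}. There is a universal $\kappa_2>0$ such that, for $p\ge2$, one can find at least $e^{\kappa_2p^2}$ orthogonal projections of $\R^p$ of rank $\lfloor p/2\rfloor$ at mutual Frobenius distance at least $\kappa_2\sqrt p$.

Let $\Pi$ be $\F_0$-measurable and uniform on such a family, and put $H=2\Pi-\Id$. Then $H^2=\Id$, and the spectrum of $H$ is deterministic. Set
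$$t_*=\lfloor n/2\rfloor/n\in[1/3,1/2],\qquad\delta=\zeta\min\{1,\sqrt{p/n}\},$$
with $\zeta\le1/2$ a small universal constant. On $[0,t_*]$ we take $c_t=\frac12(\Id+\delta H)$. Let $Z^-$ denote the observations up to time $t_*$.

Let $H'$ be drawn from the conditional law of $H$ given $Z^-$, by means of an auxiliary $\F_0$-measurable uniform variable independent of $H$. Then $H'$ is $\F_{t_*}$-measurable, and $(Z^-,H')$ has the same law as $(Z^-,H)$. The divergence of $\mathcal N(0,\Id+\delta H)$ from $\mathcal N(0,\Id)$ is at most $p\delta^2/2$. The mutual information between $H$ and $Z^-$ is therefore at most $np\delta^2\le\zeta^2p^2$. For small $\zeta$ and large $p$, Fano's inequality gives $\PP[H'\ne H]\ge1/2$. Hence
\begin{equation}\label{far}
\E\|H-H'\|_F^2\gtrsim p .
\end{equation}

\subsubsection*{Completion of the proof}
On $(t_*,1]$, let $c_t=\frac12(\Id+\delta H)$ in model $0$ and $c_t=\frac12(\Id+\delta H')$ in model $1$. With $\sigma_t=c_t^{1/2}$, both models satisfy Assumption \ref{basic}. Since $(Z^-,H)$ and $(Z^-,H')$ have the same law, so do the complete observations in the two models.

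In model $0$ the spectrum of $\Sigma$ is a deterministic vector $\lambda^0$, with entries $(1\pm\delta)/2$. In model $1$ we have $\Sigma=\frac12(\Id+\delta G)$, where $G=t_*H+(1-t_*)H'$ satisfies $\|G\|\le1$ and
$$\tr G^2=p-t_*(1-t_*)\|H-H'\|_F^2 .$$
In that model, therefore,
$$d\big(\lambda^0,\lambda(\Sigma)\big)\ge\frac\delta{2p}\sum_k\big(1-|\lambda_k(G)|\big)\ge\frac\delta{4p}\big(p-\tr G^2\big)\ge\frac{\delta}{18p}\|H-H'\|_F^2 .$$
Any estimator $\widehat\lambda$ has the same law in both models. By the triangle inequality and \eqref{far},
\begin{align*}
\E_0\,d(\widehat\lambda,\lambda^0)+\E_1\,d\big(\widehat\lambda,\lambda(\Sigma)\big)
&=\E_1\big[d(\widehat\lambda,\lambda^0)+d\big(\widehat\lambda,\lambda(\Sigma)\big)\big]\\
&\ge\E_1\,d\big(\lambda^0,\lambda(\Sigma)\big)\gtrsim\delta .
\end{align*}
This is the required lower bound. \qed

\end{document}
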